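\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}

\title[The weighted Fefferman--Stein inequality]{The best constant in the weighted Fefferman--Stein inequality\\ is of order $n\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The centered Hardy--Littlewood maximal operator $M$ in $\R^n$ maps $L^1(Mw)$ into $L^{1,\infty}(w)$ for every weight $w$. We show that the best constant in this inequality of Fefferman and Stein is of exact order $n\log n$. The order is also found when the radii are restricted to an arbitrary set. If the ball is replaced by any other symmetric convex body, the constant still grows at least linearly in $n$. The upper estimate comes from a smooth stopping procedure, and the lower estimates from a random construction.
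\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $K$ be a convex body in $\R^n$, symmetric about the origin, where $n\ge2$. For a locally integrable function $f$, the averages and the centered maximal function associated with $K$ are
$$
A_rf(x)=\frac1{|rK|}\int_{x+rK}f(y)\,dy,\qquad Mf(x)=\sup_{r>0}A_r|f|(x).
$$
By a weight we mean any nonnegative, locally integrable function $w$, and $w(E)$ is the integral of $w$ over the set $E$. Let $F(K)$ be the smallest constant such that
\begin{equation}\label{FS}
w\{x\in\R^n:\,Mf(x)>\alpha\}\le\frac{F(K)}{\alpha}\int|f|\,Mw\,dx
\end{equation}
for all $f$, all weights $w$ and all $\alpha>0$. Our main concern is the case when $K$ is the Euclidean unit ball $B$.

The inequality \eqref{FS} is due to C.~Fefferman and E.~M.~Stein \cite{FS}, who used it to obtain their vector-valued maximal theorem. It contains the weak type $(1,1)$ of $M$ for Lebesgue measure and for all $A_1$ weights. The usual proof combines a covering lemma with the replacement of a ball by a larger one with another center. Each of these two steps costs a factor exponential in $n$.

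Much more is known about the dependence on $n$ when $w=1$. Stein and J.-O.~Str\"omberg \cite{SS} obtained the bound $O(n\log n)$ for every $K$, and $O(n)$ for the ball. A.~Naor and T.~Tao \cite{NT} extended the first of these bounds to a large class of metric measure spaces, where they also found the bound $O(\log n)$ for dyadic radii. They showed by means of a specially constructed space that these orders cannot be improved in that generality. For the cube, the constants are unbounded, as proved by J.~M.~Aldaz \cite{Aldaz}; see \cite{Aubrun,IS} for rates. For the ball, D.~Spector and C.~B.~Stockdale \cite{SpSt} recently reached $O(\sqrt n\log n)$. Then Z.~Wang, J.~Yu, F.~Zhang, X.~Zhang and S.~Zhao \cite{W} reached $O(\log\log n)$, and a further version of their preprint announces a bound independent of $n$.

In the weighted setting, J.~Duoandikoetxea and L.~Vega \cite{DV} gave dimension-free $L^p$ estimates for special weights, such as fixed powers of $|x|$. The vector-valued maximal theorem also holds with constants independent of $n$, but the proof by L.~Deleaval and C.~Kriegler \cite{DK} does not yield \eqref{FS}. That arbitrary weights may behave differently from $w=1$ is seen on homogeneous trees. There the unweighted inequality holds \cite{NT}, whereas S.~Ombrosi, I.~P.~Rivera-R\'ios and M.~D.~Safe \cite{ORS} showed that the analog of \eqref{FS} is false. As far as we know, the growth of $F(B)$ has remained undetermined, and no subexponential upper bound has been given.

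We settle this problem.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $n\ge2$
$$
c\,n\log n\le F(B)\le C\,n\log n .
$$
\end{theorem}

Thus, once weights are allowed, the order $n\log n$ of Stein and Str\"omberg is attained by Euclidean balls and Lebesgue measure. Neither their bound $O(n)$ nor any of its recent improvements extends to \eqref{FS}. Changing the body does not lead to a bounded constant, either.

\begin{theorem}\label{bodies}
There is an absolute constant $c>0$ such that $F(K)\ge c\,n$ for every symmetric convex body $K\subset\R^n$.
\end{theorem}

Theorem \ref{main} will be obtained as a special case of Theorem \ref{radii}, which gives the order of the best constant for an arbitrary set of radii.

\medskip

Here is the plan of the paper. Section \ref{sec-radii} contains the notation and the statement of Theorem \ref{radii}. In Section \ref{sec-stop} we set up a stopping procedure, which leads in Section \ref{sec-upper} to the upper estimate. The two geometric tools needed for the lower estimates are prepared in Section \ref{sec-geom}. They are used in Section \ref{sec-lower} to construct a random function and a random weight, and this completes the proofs of the three theorems. Finally, Section \ref{sec-p} deals with the strong type inequality for $p>1$, where we get polynomial bounds from both sides but not the exact order.

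\medskip

The letters $c$ and $C$ stand for positive absolute constants, which may change from line to line; in particular, they never depend on $n$ or $K$. We write $X\lesssim Y$ or $Y\gtrsim X$ if $X\le CY$, and $X\simeq Y$ if $X\lesssim Y\lesssim X$. Further, $t_+=\max(t,0)$, and $\E$ denotes expectation.

\section{Arbitrary sets of radii}\label{sec-radii}

Let $\|\cdot\|$ be the norm whose unit ball is $K$. Multiplying Lebesgue measure by a constant does not affect \eqref{FS}, so we normalize it by $|K|=1$. Then
$$
A_rf=\beta_r*f,\qquad\text{where}\quad\beta_r=r^{-n}\chi_{rK}.
$$
For any nonnegative function or measure $g$, one has
\begin{equation}\label{shift}
A_rg(x)\le(R/r)^n\,A_Rg(y)\qquad\text{if}\quad R\ge r+\|x-y\|.
\end{equation}

Given a nonempty set $\Lambda\subset(0,\infty)$, we put $M_\Lambda f=\sup_{r\in\Lambda}A_r|f|$. Let $F(K,\Lambda)$ be the smallest constant for which
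\begin{equation}\label{FSL}
w\{M_\Lambda f>\alpha\}\le\frac{F(K,\Lambda)}{\alpha}\int|f|\,Mw\,dx
\end{equation}
always holds. Notice that the full maximal operator is kept on the right. This constant is unchanged when $\Lambda$ is dilated. It is at least $1$, as one sees by taking $w=1$ and $f=\chi_{RK}$ with $R$ large.

We measure the size of $\Lambda$ by means of the set of integers
$$
J(\Lambda)=\{\lfloor n\log_2r\rfloor:\,r\in\Lambda\}.
$$
Let $N(\Lambda)$ be the largest number of elements of $J(\Lambda)$ contained in a closed interval of length $n\log_2n$. Roughly speaking, this counts the radii of $\Lambda$ in an interval $[r,nr]$, two radii being identified if the corresponding balls have comparable volumes.

\begin{theorem}\label{radii}
For all $n\ge2$ and all nonempty $\Lambda\subset(0,\infty)$, one has $F(B,\Lambda)\simeq N(\Lambda)$.
\end{theorem}

The choice $\Lambda=(0,\infty)$ gives Theorem \ref{main}. For $\Lambda=[1,2]$ the order is $n$, and for the dyadic radii it is $\log n$.

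\section{The stopping procedure}\label{sec-stop}

In this section and the next, $K=B$. We fix a weight $w$ and a bounded function $f\ge0$ with compact support.

For a single radius, \eqref{FSL} follows from Fubini's theorem, and the difficulty is to sum over widely separated scales. In the unweighted case this is achieved in \cite{NT} by random partitions, or by the random selection of balls due to E.~Lindenstrauss \cite{Li}. As in those arguments, we go from large scales to small ones and discard a region once $f$ has been found to be dense there. But now the $w$-measure of the discarded region must be paid for in terms of $Mw$. We therefore discard points gradually, at a rate which is a slowly varying function of the point.

For $k=0,1,\ldots$ let
$$
s_k=(4n)^k,\qquad\Psi_k=\beta_{s_0}*\beta_{s_1}*\cdots*\beta_{s_k},\qquad v_k=\Psi_k*f.
$$
The kernel $\Psi_k$ is even, has integral $1$ and is supported in $2s_kB$. Define
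$$
b_k=(1-1/v_k)_+,\qquad h_k=\Psi_k*b_k,\qquad S_k=\exp\Big(-\sum_{j\ge k}h_j\Big),
$$
with $b_k=0$ where $v_k=0$. The functions $b_k$ and $h_k$ take values in $[0,1]$, and
\begin{equation}\label{bk}
b_k\le v_kb_k=(v_k-1)_+ .
\end{equation}
In particular $h_k\le\|v_k\|_\infty\le s_k^{-n}\|f\|_1$, so that the series converges and $S_k$ increases to $1$ as $k\to\infty$. One can think of $S_k(x)$ as the probability that $x$ has survived all the scales $s_j$ with $j\ge k$.

\begin{lemma}\label{survival}
(a) If $|x-y|\le s_k/n$, then $S_k(x)\le e^2S_k(y)$.

(b) One has
$$
\sum_{k\ge0}h_kS_k\le1-S_0\le\sum_{k\ge0}h_kS_{k+1}.
$$
\end{lemma}

\begin{proof}
The function $h_j$ is the convolution of $\beta_{s_j}$ and a function with values in $[0,1]$. For $j\ge k$, the balls of radius $s_j$ centered at $x$ and $y$ have in common a ball of radius $s_j-|x-y|$. Hence
$$
|h_j(x)-h_j(y)|\le1-\Big(1-\frac{|x-y|}{s_j}\Big)^n\le\frac{n|x-y|}{s_j}\le\frac{s_k}{s_j},
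$$
and summation over $j\ge k$ gives (a). Since $S_{k+1}=e^{h_k}S_k$, we have
$$
h_kS_k\le S_{k+1}-S_k\le h_kS_{k+1},
$$
and summation over $k$ gives (b).
\end{proof}

Any convolution $\kappa=\beta_{r_1}*\cdots*\beta_{r_m}$ is radial and log-concave, and thus a nonincreasing function of $|x|$. It is therefore an average of kernels $\beta_r$, so that
\begin{equation}\label{radial}
\kappa*w\le Mw .
\end{equation}
The next lemma is the basic estimate. The point is that its right-hand side can be summed in $k$, by Lemma \ref{survival}(b).

\begin{lemma}\label{charge}
Let $k\ge0$ and $\kappa=\beta_{r_1}*\cdots*\beta_{r_m}$, where $m\ge1$, $r_1\ge ns_k$ and $r_1+\cdots+r_m\le4ns_{k+1}$. Then
$$
\int\big(\kappa*(v_k-1)_+\big)\,S_{k+3}\,w\,dx\lesssim\int f\,h_kS_k\,Mw\,dy .
$$
\end{lemma}

\begin{proof}
Because of \eqref{bk}, the left-hand side equals
\begin{equation}\label{triple}
\iiint w(x)\,S_{k+3}(x)\,\kappa(x-z)\,b_k(z)\,\Psi_k(z-y)\,f(y)\,dz\,dx\,dy .
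\end{equation}
Where the integrand does not vanish, $|z-y|\le2s_k$ and
$$
|x-y|\le4ns_{k+1}+2s_k\le s_{k+3}/n.
$$
By Lemma \ref{survival}(a) and the inequality $h_j\le1$, we then have
$$
S_{k+3}(x)\le e^2S_{k+3}(y)\le e^5S_k(y).
$$
Let $\tilde\kappa$ be defined like $\kappa$, but with $r_1$ replaced by $r_1+2s_k$. Since $(1+2s_k/r_1)^n\le e^2$, it follows from \eqref{shift} that $\kappa(x-z)\le e^2\tilde\kappa(x-y)$.

We insert these two estimates in \eqref{triple}. The integration in $z$ then produces $h_k(y)$. That in $x$ produces $\tilde\kappa*w(y)$, which is at most $Mw(y)$ by \eqref{radial}.
\end{proof}

\section{The upper estimate}\label{sec-upper}

We first pay for the points which have been discarded.

\begin{proposition}\label{discard}
One has $\displaystyle\int(1-S_0)\,w\,dx\lesssim\int f\,Mw\,dy$.
\end{proposition}

\begin{proof}
Lemma \ref{survival}(b) and the monotonicity of $S_k$ in $k$ imply
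$$
1-S_0\le h_0+\sum_{k\ge0}h_{k+1}S_{k+3}.
$$
Here $h_0\le\Psi_0*\Psi_0*f$, so that $\int h_0\,w\le\int f\,Mw$ by \eqref{radial}.

Since $v_{k+1}=\beta_{s_{k+1}}*v_k$, we get from \eqref{bk} and Jensen's inequality
$$
h_{k+1}\le\Psi_{k+1}*(v_{k+1}-1)_+\le\beta_{s_{k+1}}*\Psi_{k+1}*(v_k-1)_+ .
$$
Lemma \ref{charge} applies to $\kappa=\beta_{s_{k+1}}*\Psi_{k+1}$, and we conclude that
$$
\sum_{k\ge0}\int h_{k+1}S_{k+3}\,w\,dx\lesssim\int f\,\Big(\sum_{k\ge0}h_kS_k\Big)\,Mw\,dy\le\int f\,Mw\,dy. \qedhere
$$
\end{proof}

\begin{proposition}\label{upper}
For every $\Lambda$, one has $F(B,\Lambda)\lesssim N(\Lambda)$.
\end{proposition}

\begin{proof}
Dilation of $\Lambda$ by a power of $2$ changes neither side. By monotone convergence, we can thus assume that $\Lambda\subset[n,\infty)$ and that $f$ is as in Section \ref{sec-stop}. By homogeneity, it is enough to consider $\alpha=32$.

Given $r\in\Lambda$, choose $k\ge0$ with $ns_k\le r<ns_{k+1}$, and set $R=2^{(j+4)/n}$, where $j=\lfloor n\log_2r\rfloor$. Let $\mathcal R_k$ be the set of all the numbers $R$ which arise in this way for a given $k$. The corresponding integers $j$ lie in an interval of length $n\log_2(4n)+1$, and so
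\begin{equation}\label{count}
\#\mathcal R_k\lesssim N(\Lambda).
\end{equation}

We have $8\le(R/r)^n\le16$. It follows that $R\le4r\le4ns_{k+1}$, and also that $R\ge r(1+2/n)\ge r+2s_k$. The last inequality implies $\chi_{RB}*\Psi_k\ge\chi_{rB}$, whence
$$
A_rf\le16\,A_Rv_k\le16+16\,A_R(v_k-1)_+ .
$$
At each point where $M_\Lambda f>32$, one therefore has $A_R(v_k-1)_+>1$ for some $k$ and some $R\in\mathcal R_k$. Writing $1=(1-S_0)+S_0$ and using $S_0\le S_{k+3}$, we arrive at
$$
\chi_{\{M_\Lambda f>32\}}\le(1-S_0)+\sum_{k\ge0}\,\sum_{R\in\mathcal R_k}S_{k+3}\,A_R(v_k-1)_+ .
$$
Now integrate against $w$. Proposition \ref{discard}, Lemma \ref{charge} with $\kappa=\beta_R$, and \eqref{count} lead to
$$
w\{M_\Lambda f>32\}\lesssim\int f\,Mw\,dy+N(\Lambda)\int f\,\Big(\sum_{k\ge0}h_kS_k\Big)\,Mw\,dy.
$$
The last sum is at most $1$, and the proposition follows.
\end{proof}

\section{Some convex geometry}\label{sec-geom}

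From now on, $K$ is again an arbitrary symmetric convex body. In this section, $\vol_k$ is the usual $k$-dimensional volume, and $\omega_k$ is the volume of the Euclidean unit ball in $\R^k$.

\subsection{The overlap of two translates}
Set
$$
\Gamma(z)=|K\cap(K+z)|,\qquad z\in\R^n .
$$
This function is even, with $\Gamma(0)=1$, and it is log-concave by the Brunn--Minkowski inequality. In particular, it is nonincreasing along rays from the origin. The following estimate is known; the argument goes back to M.~Schmuckenschl\"ager \cite{Schm}.

\begin{lemma}\label{overlap}
For $t>0$, one has $\big|\{z:\,\Gamma(z)\ge e^{-t}\}\big|\le(4t/\sqrt n)^n$.
\end{lemma}

\begin{proof}
Let $P_zK$ be the orthogonal projection of $K$ on $z^\perp$. By considering the chords of $K$ parallel to $z$, one finds that the right derivative of $s\mapsto\Gamma(sz)$ at $0$ is $-\pi(z)/\vol_n(K)$, where $\pi(z)=|z|\vol_{n-1}(P_zK)$. Log-concavity then gives $\Gamma(z)\le\exp(-\pi(z)/\vol_n(K))$. So the set in the lemma is contained in $t\vol_n(K)\,\Pi^\circ$, where $\Pi^\circ=\{z:\pi(z)\le1\}$ is the polar projection body of $K$. Petty's projection inequality \cite{Petty} says that
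$$
\vol_n(K)^{n-1}\vol_n(\Pi^\circ)\le(\omega_n/\omega_{n-1})^n .
$$
It only remains to observe that
$$
\frac{\omega_n}{\omega_{n-1}}=\int_{-1}^1(1-u^2)^{(n-1)/2}\,du\le\sqrt{\frac{2\pi}{n-1}}\le\frac4{\sqrt n}. \qedhere
$$
\end{proof}

\subsection{Trees of balls}
Let $L\ge0$ be an integer. We denote by $\sigma$ a word in the letters $0$ and $1$ of length $|\sigma|\le L$, the empty word $\emptyset$ included. The words of length $L$ are called leaves and denoted by $\zeta$. The notation $\sigma'\preceq\sigma$ means that $\sigma'$ is an initial segment of $\sigma$, possibly equal to $\sigma$.

\begin{definition}\label{tree}
Let $a\ge2$ and $2^L\le n$. A \emph{tree of depth $L$ in $K$, with constant $a$,} consists of points $x_\sigma\in K$, one for each word, and Borel sets $T_\zeta\subset K$, one for each leaf. The sets $T_\zeta$ are required to have a common measure $\vartheta\ge n^{-a}$, and each $y\in T_\zeta$ must satisfy
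\begin{equation}\label{T1}
\|y-x_\sigma\|^n\le a\,2^{-|\sigma|}\qquad\text{for all }\sigma\preceq\zeta
\end{equation}
and
\begin{equation}\label{T2}
\sum_{\sigma:\ \|y-x_\sigma\|\le s}2^{-|\sigma|}\le a\,s^n\qquad\text{for all }s>0 .
\end{equation}
\end{definition}

In \eqref{T2}, all the words are taken into account. This condition says that the measure $\sum_\sigma2^{-|\sigma|}\delta_{x_\sigma}$, whose total mass is $L+1$, has a maximal function bounded by $a$ on each $T_\zeta$.

Every $K$ contains a tree of depth $0$ with constant $2$, given by
\begin{equation}\label{trivial}
x_\emptyset=0,\qquad T_\emptyset=\{y:\,1/2\le\|y\|^n\le1\}.
\end{equation}

\subsection{A deep tree in the Euclidean ball}
The factor $\log n$ in the lower estimate of Theorem \ref{main} will come from the next lemma.

\begin{lemma}\label{deep}
There is an absolute constant $a$ such that, for all large $n$, the ball $B$ contains a tree of depth $L=\lfloor(\log_2n)/16\rfloor$ with constant $a$.
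\end{lemma}

\begin{proof}
The number of nonempty words is $D=2^{L+1}-2\le2n^{1/16}$. We use these words to label the first $D$ coordinate vectors $e_\sigma$ of $\R^n$, and write points as $y=(\xi/\sqrt n,\,y')$, with $\xi=(\xi_\sigma)\in\R^D$ and $y'\in\R^{n-D}$. Define
$$
x_\sigma=\frac6{\sqrt n}\sum_{\emptyset\ne\sigma'\preceq\sigma}e_{\sigma'}
\qquad\text{and}\qquad
u_\sigma=u_\sigma(\xi)=\sum_{\emptyset\ne\sigma'\preceq\sigma}(18+\log2-6\,\xi_{\sigma'}).
$$
Then $x_\sigma\in B$ for large $n$, and
\begin{equation}\label{dist}
|y-x_\sigma|^2=|y|^2+\frac2n\,\big(u_\sigma-|\sigma|\log2\big).
\end{equation}

Fix a leaf $\zeta$, and let $\sigma\wedge\zeta$ be the longest common initial segment of $\sigma$ and $\zeta$. We say that $\sigma$ is of type $(i,\ell)$ if $|\sigma\wedge\zeta|=i$ and $|\sigma|=i+\ell$. There are at most $2^\ell$ words of this type. Let $G_\zeta$ be the set of those $\xi\in\R^D$ for which
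\begin{enumerate}
\item[(i)] $|u_\sigma|\le1$ for all $\sigma\preceq\zeta$;
\item[(ii)] $u_\sigma-u_{\sigma\wedge\zeta}\ge2\ell$ whenever $\sigma$ is of a type $(i,\ell)$ with $\ell\ge1$;
\item[(iii)] $|\xi|\le n^{1/4}$.
\end{enumerate}
Then set
$$
T_\zeta=\{y:\ \xi\in G_\zeta,\ \ 1-1/n\le|y|^2\le1\}.
$$
The automorphisms of the binary tree act on $\R^n$ by permuting coordinates, and they act transitively on the leaves. Hence all the $T_\zeta$ have the same measure.

We first verify \eqref{T1} and \eqref{T2}. Let $y\in T_\zeta$. By (iii), the quantity $u_\sigma-|\sigma|\log2$ is $O(n^{1/3})$. Taking logarithms in \eqref{dist}, we see that
$$
|y-x_\sigma|^n\simeq2^{-|\sigma|}e^{u_\sigma}
$$
for all $\sigma$. Thus \eqref{T1} follows from (i). If $\sigma$ is of type $(i,\ell)$ with $\ell\ge0$, then $u_\sigma\ge2\ell-1$ by (i) and (ii), and so
$$
|y-x_\sigma|^n\gtrsim2^{-i-\ell}e^{2\ell}\ge2^{\ell-i}.
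$$
The sum of $2^{-|\sigma|}$ over the words of type $(i,\ell)$ is at most $2^{-i}$. The left-hand side of \eqref{T2} is therefore no larger than
$$
\sum_{\ell\ge0}\ \sum_{i:\ 2^{-i}\le C2^{-\ell}s^n}2^{-i}\lesssim\sum_{\ell\ge0}2^{-\ell}s^n\lesssim s^n .
$$

Next, we estimate $\gamma(G_\zeta)$, where $\gamma$ is the standard Gaussian measure in $\R^D$. Suppose that the inequality in (i) holds for the predecessor of a word $\sigma\preceq\zeta$. Then it holds for $\sigma$ precisely when $\xi_\sigma$ lies in a certain interval of length $1/3$, contained in $[0,4]$. Such an interval has Gaussian measure at least $e^{-8}/(3\sqrt{2\pi})>2^{-15}$. So (i) has probability at least $2^{-15L}$.

For $\sigma$ of type $(i,\ell)$ with $\ell\ge1$, the difference in (ii) is a Gaussian variable with mean larger than $18\ell$ and variance $36\ell$. It is less than $2\ell$ with probability at most $\exp(-(16\ell)^2/(72\ell))\le e^{-3\ell}$. For each fixed $i\in\{0,\ldots,L-1\}$, the inequalities in (ii) thus hold with probability at least $1-\sum_{\ell\ge1}2^\ell e^{-3\ell}\ge1/2$. These $L$ events and the event (i) depend on disjoint sets of coordinates. Consequently, (i) and (ii) hold together with probability at least $2^{-16L}\ge1/n$. Finally, (iii) fails with probability at most
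$$
e^{-\sqrt n/4}\int e^{|\xi|^2/4}\,d\gamma(\xi)=2^{D/2}e^{-\sqrt n/4}.
$$
We conclude that $\gamma(G_\zeta)\ge1/(2n)$ for large $n$.

It remains to pass from $G_\zeta$ to $T_\zeta$. Integrating first in $y'$ and recalling that $|B|=1$, we get
$$
|T_\zeta|=\frac{\omega_{n-D}}{\omega_n\,n^{D/2}}\int_{G_\zeta}\Big[\Big(1-\frac{|\xi|^2}n\Big)^{\frac{n-D}2}-\Big(1-\frac{|\xi|^2+1}n\Big)^{\frac{n-D}2}\Big]\,d\xi,
$$
with the usual Lebesgue measure $d\xi$. The bracket is at least
$$
(1-e^{-1/4})\,(1-|\xi|^2/n)^{n/2}\gtrsim e^{-|\xi|^2/2},
$$
because of (iii). Since $D$ is even and $\omega_{k-2}/\omega_k=k/(2\pi)$, the factor in front of the integral is at least $(1-D/n)^{D/2}(2\pi)^{-D/2}\gtrsim(2\pi)^{-D/2}$. Hence $|T_\zeta|\gtrsim\gamma(G_\zeta)$, and $|T_\zeta|\ge n^{-2}$ for large $n$. This ends the proof.
\end{proof}

\section{The lower estimates}\label{sec-lower}

We now show that the effect of one tree can be multiplied by a number of order $n$. Copies of the tree, of about $n$ different sizes, will be scattered sparsely and independently in space. The weight is carried by their points $x_\sigma$, and $f$ lives where the sets $T_\zeta$ of all the sizes meet. This intersection has extremely small density. Nevertheless, Lemma \ref{overlap} will show that a typical copy of the tree gets its share of it.

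\begin{proposition}\label{lower}
Assume that $K$ contains a tree of depth $L$ with constant $a$, and let $m_0=\lfloor n/(8a+24)\rfloor$. Assume also that $P$ out of some $m_0(L+1)$ consecutive integers belong to $J(\Lambda)$. If $n$ is large enough, depending only on $a$, then
$$
F(K,\Lambda)\ge c_a\,P,
$$
where $c_a>0$ depends only on $a$.
\end{proposition}

The proof occupies the next three subsections, in which the implicit constants are allowed to depend on $a$. After a dilation of $\Lambda$, we can assume that there is a set $\mathcal Q\subset\{1,\ldots,m_0(L+1)\}$ with $P$ elements and, for each $q\in\mathcal Q$, a radius $r_q\in\Lambda$ satisfying
\begin{equation}\label{rq}
3a\,2^q\le r_q^n\le6a\,2^q .
\end{equation}

\subsection{The random function and the random weight}
The function
$$
\tau=\frac1{2^L\vartheta}\sum_\zeta\chi_{T_\zeta}
$$
is a probability density, supported in $K$ and bounded by $n^a$. We set
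$$
\eta=n^{-4},\qquad\rho_m=2^{m(L+1)/n}\quad(1\le m\le m_0),\qquad\rho=\rho_{m_0},\qquad R=n\rho .
$$
Since $2^{L+1}\le2n$, one has
\begin{equation}\label{rho}
\rho^n\le(2n)^{m_0}\qquad\text{and}\qquad R\le2n^2 .
\end{equation}

Let $X_1,\ldots,X_{m_0}$ be independent Poisson point processes in $\R^n$, where $X_m$ has constant intensity $\eta\rho_m^{-n}$. Define
$$
g_m(y)=\frac1\eta\sum_{z\in X_m}\tau\Big(\frac{y-z}{\rho_m}\Big)
\qquad\text{and}\qquad
f=\chi_{RK}\prod_{m=1}^{m_0}g_m .
$$
The formulas for the mean and the covariance of Poisson sums give $\E\,g_m(y)=1$ and
\begin{equation}\label{cov}
\E\,g_m(y)g_m(y')=1+\frac1\eta\int\tau(u)\,\tau\Big(u-\frac{y-y'}{\rho_m}\Big)\,du\le1+n^{2a+4}\,\Gamma\Big(\frac{y-y'}\rho\Big).
\end{equation}
In the last step, we used the monotonicity of $\Gamma$ along rays.

The weight is $w=\beta_{1/n}*\nu$, where
$$
\nu=\sum_{m=1}^{m_0}\ \sum_{z\in X_m\cap(R-\rho)K}\ \sum_\sigma\rho_m^n\,2^{-|\sigma|}\,\delta_{z+\rho_mx_\sigma}.
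$$
Almost surely, $f$ and $w$ are bounded and compactly supported.

The atom of $\nu$ indexed by $(m,z,\sigma)$ has mass $2^q$ with $q=m(L+1)-|\sigma|$, and we call $q$ its order. Each $q\in\{1,\ldots,m_0(L+1)\}$ corresponds to exactly one pair $(m,|\sigma|)$. Since there are $2^{|\sigma|}$ words of length $|\sigma|$, the atoms of a given order have expected total mass
\begin{equation}\label{mass}
\eta\,(R-\rho)^n\ge\eta R^n/4,
\end{equation}
and their mean distribution has density at most $\eta$. The number of orders is at most $n^2$. For all $s>0$ and all $y$, it follows that
\begin{equation}\label{density}
\E\,A_s\nu(y)\le n^{-2}\qquad\text{and}\qquad\E\,A_sw(y)\le n^{-2}.
\end{equation}

\subsection{The size of the level set}

\begin{lemma}\label{level}
With $\alpha=1/(13a\eta)$, one has $\E\,w\{M_\Lambda f>\alpha\}\gtrsim P\eta R^n$.
\end{lemma}

\begin{proof}
Fix $m$ and condition on $X_m$. Consider an atom $(m,z,\sigma)$ of order $q\in\mathcal Q$. The function
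$$
\varphi(y)=\frac1{2^{L-|\sigma|}\,\vartheta\,\rho_m^n}\sum_{\zeta\succeq\sigma}\chi_{T_\zeta}\Big(\frac{y-z}{\rho_m}\Big)
$$
is a probability density, supported in $RK$ and bounded by $n^a$. Moreover, $g_m\ge\eta^{-1}2^q\varphi$.

Let $x$ be any point with $\|x-z-\rho_mx_\sigma\|\le1/n$. If $\varphi(y)\ne0$, then \eqref{T1} and \eqref{rq} imply
$$
\|y-x\|\le(a2^q)^{1/n}+1/n\le(a2^q)^{1/n}(1+1/n)\le r_q .
$$
Using the other inequality in \eqref{rq}, we obtain
\begin{equation}\label{Z}
M_\Lambda f(x)\ge A_{r_q}f(x)\ge\frac Z{6a\eta},\qquad\text{where}\quad Z=\int\varphi(y)\prod_{l\ne m}g_l(y)\,dy .
\end{equation}

The processes $X_l$ with $l\ne m$ are not affected by the conditioning, so $\E Z=1$. To estimate $\E Z^2$, we introduce the set $\Omega=\{\Gamma\ge n^{-2a-5}\}$. Lemma \ref{overlap} shows that $|\Omega|\le n^{-n/3}$ for large $n$. By \eqref{cov} and independence, the expectation of $\prod_{l\ne m}g_l(y)g_l(y')$ is at most $(1+1/n)^{m_0}\le e$ if $y-y'\notin\rho\,\Omega$, and it is always at most $(2n^{2a+4})^{m_0}$. With \eqref{rho}, this yields
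$$
\E Z^2\le e+(2n^{2a+4})^{m_0}\,n^a\rho^n|\Omega|\le e+n^{a+(2a+6)m_0-n/3}\le3
$$
for large $n$, since $(2a+6)m_0\le n/4$. The Paley--Zygmund inequality now shows that $Z\ge1/2$ with probability at least $1/12$.

When $Z\ge1/2$, it follows from \eqref{Z} that the contribution of our atom to $w$ is entirely supported in $\{M_\Lambda f>\alpha\}$. Summing over the atoms with orders in $\mathcal Q$ and applying \eqref{mass}, we get the lemma.
\end{proof}

\subsection{The maximal function of the weight}

\begin{lemma}\label{rhs}
One has $\displaystyle\E\int f\,Mw\,dy\lesssim R^n$.
\end{lemma}

\begin{proof}
It suffices to show that $\E\,f(y)Mw(y)\lesssim1$ for each $y\in RK$. The Mecke formula \cite[Theorem 4.1]{LP} states that a Poisson process $X$ with intensity measure $\mu$ satisfies
$$
\E\sum_{z\in X}H(z,X)=\int\E\,H(z,X\cup\{z\})\,d\mu(z)
$$
for all measurable $H\ge0$. For any nonnegative functional $\Phi$, we thus have
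$$
\E\,g_m(y)\Phi(X_m)=\int\tau(u)\,\E\,\Phi\big(X_m\cup\{y-\rho_mu\}\big)\,du .
$$
We apply this for each $m$ in turn. Since $M$ is subadditive and $\int\tau=1$, the result is
\begin{equation}\label{palm}
\E\,f(y)Mw(y)\le\E\,Mw(y)+\sup_uM(\beta_{1/n}*\nu_u)(y).
\end{equation}
The supremum is taken over all $u=(u_m)_{m=1}^{m_0}$ with $u_m\in\bigcup_\zeta T_\zeta$, and
$$
\nu_u=\sum_{m=1}^{m_0}\sum_\sigma\rho_m^n\,2^{-|\sigma|}\,\delta_{y-\rho_m(u_m-x_\sigma)} .
$$

Consider the first term on the right in \eqref{palm}. If $s\le n^{-2}$, then \eqref{shift} gives $A_sw(y)\le e\,A_{1/n+1/n^2}\,\nu(y)$. If $s\ge3R$, then $A_sw(y)\le A_{3R}w(y)$, since $w$ is supported in $y+3RK$. For $n^{-2}\le s\le3R$, we can replace $s$ by the next larger integer power of $2^{1/n}$, at the cost of a factor $2$. In view of \eqref{rho}, this involves at most $Cn\log n$ radii. Now \eqref{density} implies
$$
\E\,Mw(y)\lesssim n^{-2}\,n\log n\lesssim1 .
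$$

To deal with the second term, let $\mu_m(s)$ be the mass that the $m$th part of $\nu_u$ gives to $y+sK$. By \eqref{T2},
$$
\mu_m(s)=\rho_m^n\sum_{\sigma:\ \|u_m-x_\sigma\|\le s/\rho_m}2^{-|\sigma|}\le\min\big(a\,s^n,\ (L+1)\rho_m^n\big).
$$
Assume that these numbers do not all vanish, and let $m$ be the largest index with $\mu_m(s)\ne0$. Then
\begin{equation}\label{top}
1\le2^{-L}\rho_m^n\le\mu_m(s)\le a\,s^n .
\end{equation}
The indices $m$ and $m-1$ contribute at most $2as^n$, and the remaining ones at most
$$
(L+1)\sum_{l\le m-2}\rho_l^n\le2(L+1)\,2^{-2(L+1)}\rho_m^n\le2^{-L}\rho_m^n\le a\,s^n .
$$
Thus $\nu_u(y+sK)\le3as^n$ for all $s>0$. It also follows from \eqref{top} that $\nu_u(y+sK)=0$ for $s\le3/4$, if $n$ is large. Hence
$$
A_s(\beta_{1/n}*\nu_u)(y)\le s^{-n}\,\nu_u\big(y+(s+1/n)K\big)
$$
vanishes for $s\le1/2$ and is at most $3ae^2$ for $s>1/2$. The lemma is proved.
\end{proof}

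We now apply \eqref{FSL} to each realization of $f$ and $w$, with $\alpha=1/(13a\eta)$, and take expectations. Lemmas \ref{level} and \ref{rhs} give
$$
P\eta R^n\lesssim F(K,\Lambda)\,\eta R^n,
$$
which proves Proposition \ref{lower}.

\subsection{Proofs of the theorems}
Since $F(K,\Lambda)\ge1$, the lower estimates need only be verified for large $n$.

For $K=B$, take the tree from Lemma \ref{deep}. Then $m_0(L+1)\gtrsim n\log n$. The integers in an interval of length $n\log_2n$ can thus be covered by a bounded number of blocks of $m_0(L+1)$ consecutive integers. So Proposition \ref{lower} applies with $P\gtrsim N(\Lambda)$. Together with Proposition \ref{upper}, this proves Theorem \ref{radii}, and hence Theorem \ref{main}.

For a general $K$, take the tree \eqref{trivial} and $\Lambda=[1,2]$. Then $J(\Lambda)=\{0,\ldots,n\}$, and Proposition \ref{lower} applies with $P=m_0\gtrsim n$. We get $F(K)\ge F(K,[1,2])\gtrsim n$, which is Theorem \ref{bodies}.

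Observe that the last estimate is sharp for every body. Indeed, $M_{[1,2]}f\le2\sum_{j=0}^nA_{2^{j/n}}|f|$, so that $F(K,[1,2])\le2(n+1)$ by Fubini's theorem. We do not know whether $F(K)\lesssim n\log n$ for all $K$. The only step in Sections \ref{sec-stop} and \ref{sec-upper} which requires the Euclidean ball is \eqref{radial}.

\section{The case $p>1$}\label{sec-p}

We return to the ball. For $1<p<\infty$, let $F_p$ be the smallest constant such that
$$
\int(Mf)^p\,w\,dx\le F_p\int|f|^p\,Mw\,dx
$$
for all $f$ and all weights $w$. Theorem \ref{main} gives a polynomial bound for $F_p$, and a simple radial example shows that $F_p$ is unbounded in $n$ for every $p$.

\begin{proposition}
For $1<p<\infty$ and $n\ge16$, one has
$$
4^{-p}\sqrt n\lesssim F_p\lesssim\frac{2^p\,p}{p-1}\,n\log n .
$$
\end{proposition}

\begin{proof}
The set $\{Mf>\alpha\}$ is contained in $\{M(f\chi_{\{|f|>\alpha/2\}})>\alpha/2\}$. Applying \eqref{FS} and integrating against $p\,\alpha^{p-1}d\alpha$, we find that $F_p\le2^pp(p-1)^{-1}F(B)$. The upper estimate follows from Theorem \ref{main}.

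For the lower estimate, take $w(x)=|x|^{2-n}$. This function is superharmonic, and so $Mw\le w$. Let $f$ be the characteristic function of the annulus $1\le|y|^2\le1+8/\sqrt n$. Given $x$ with $|x|\le1/2$, define $r$ by $r^2=1+4/\sqrt n-|x|^2\le2$. If $z$ is uniformly distributed in $B$, then
$$
\E\,\Big|\,|x+rz|^2-1-\frac4{\sqrt n}\Big|\le r^2\,\E(1-|z|^2)+2r\,\E|\langle x,z\rangle|\le\frac4n+\frac{\sqrt2}{\sqrt n}\le\frac3{\sqrt n}.
$$
By Markov's inequality, $A_rf(x)\ge1/4$. In polar coordinates, one sees that the $w$-measure of the ball $|x|\le1/2$ is $\sqrt n/32$ times that of the annulus. Hence $F_p\ge4^{-p}\sqrt n/32$.
\end{proof}

We have not determined the exact order of $F_p$ for a fixed $p>1$.

\end{document}
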